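\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{exam}[lemma]{Example}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}\ }
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{\bf The optimal order for the $p$-th moment of random matrices with
independent entries with respect to unitarily invariant norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

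\begin{abstract}
Let $f=(f_{ij})$ be an $n\times n$ matrix of independent symmetric random
variables with arbitrary distributions. We construct a non-increasing function
$h^*$ such that, for every symmetric norm $X$ on $\R^n$ and $1\le p<\infty$,
\[
 \frac1{c_0}\,\Delta\ \le\ \big(\E\|f\|_{S_X}^p\big)^{\frac1p}\ \le\
 \frac{c_0\,p}{1+\ln p}\,\Delta,\qquad
 \Delta=\Big(\int_0^1h^*(t)^pdt\Big)^{\frac1p}
 +\Big\|\sum_{k=1}^nh^*(k)e_k\Big\|_X .
\]
Here $S_X$ is the unitarily invariant norm given by $X$, and $c_0$ is an
absolute constant. The function $h^*$ is defined through tails of scalar sums of
independent variables. It also determines the tail of the operator norm and the
expected number of singular values above any level. For diagonal matrices this is
a theorem of Junge. For random signs and the operator norm it proves a conjecture
of Lata\l a and \'Swi\k{a}tkowski. The proof rests on two combinatorial estimates,
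one for closed walks and one for trees. We also obtain a Rosenthal inequality for
independent entries in noncommutative $L_p$ spaces whose constants do not depend
on $p$.
\end{abstract}

\section*{Introduction and Notation}

Rosenthal's inequality computes the moments of a sum of independent variables from
the sum of their distribution functions. Johnson and Schechtman \cite{JS} extended
this to rearrangement invariant spaces. Gordon, Litvak, Sch\"utt and Werner
\cite{GLSW}, Montgomery-Smith \cite{M2} and Junge \cite{J} replaced the sum by an
Orlicz norm or a general symmetric norm $\|\ \|_X$. Junge used his estimate to
study the matrix norms
\[
 \|a\|_{S_X}=\Big\|\sum_k s_k(a)e_k\Big\|_X ,
\]
where $s_1(a)\ge s_2(a)\ge\cdots$ are the singular values. In this paper we carry
the probabilistic estimate itself from $X$ to $S_X$.

We always assume $\|e_1\|_X=1$. Given a non-increasing function $d$ on
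$(0,\infty)$ which tends to $0$, we put
\begin{equation}\label{hstar}
 h^*(t)=\inf\{\la>0\mid d(\la)\le t\},\qquad
 \Delta_{p,X}(d)=\Big(\int_0^1h^*(t)^pdt\Big)^{\frac1p}
 +\Big\|\sum_{k=1}^nh^*(k)e_k\Big\|_X .
\end{equation}
After rescaling, the main result of \cite{J} reads as follows.

\begin{theorem}[Junge]\label{junge}
Let $f_1,\dots,f_n$ be independent and $d(\la)=\sum_i\P(|f_i|>\la)$. Then
\[
 \frac1{c_0}\Delta_{p,X}(d)\le\Big(\E\Big\|\sum_if_ie_i\Big\|_X^p\Big)^{\frac1p}
 \le\frac{c_0\,p}{1+\ln p}\,\Delta_{p,X}(d).
\]
\end{theorem}

For matrices with independent entries, most of the work concerns the expectation
of the operator norm. Seginer \cite{S} showed that for identically distributed
centered entries it is equivalent to the expected maximal length of a row or
column. Following Lata\l a \cite{L1} and Bandeira and van Handel \cite{BH},
Lata\l a, van Handel and Youssef \cite{LHY} proved the same for Gaussian entries
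with arbitrary variances. They also treated Gaussian mixtures and the Schatten
norms $S_p$, $p\ge2$. Rows and columns do not suffice for the entries
$a_{ij}\eps_{ij}$ with random signs $\eps_{ij}$, see \cite{S}. In this case
Lata\l a and \'Swi\k{a}tkowski \cite{LS} found a stronger lower bound and
conjectured that it is sharp. The best earlier result known to us is that of
Lata\l a \cite{L2}, who proved the conjecture for $a_{ij}\in\{0,1\}$, and in
general up to a factor $\ln\ln\ln n$. Meller \cite{Me} treats entries with
regularly growing moments, up to powers of $\ln\ln n$. For arbitrary entries,
Junge and Xu \cite{JX} estimate $\E\|f\|_{S_p}^p$ with constants depending on $p$.

Our result requires no regularity of the distributions and no assumption on the
norm. A \emph{line} is a row or a column, and $V$ is the set of the $2n$ lines.
We write $\ell_x(a)$ for the Euclidean length of the line $x$ of a matrix $a$. For
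$U\subset V$, the matrix $a_U$ is obtained from $a$ by putting zeros in all lines
outside $U$. A \emph{disjoint system} is a finite sequence of pairs $(u_m,v_m)$ of
unit vectors in $\ell_2^n$ such that the $u_m$ have pairwise disjoint supports,
and so have the $v_m$. For a random matrix $f$ we define
\begin{align*}
 \kappa(\la)&=\min_{I\subset V}\Big(|I|+\sum_{x\notin I}
   \P\big(\ell_x(f_{V\setminus I})>\la\big)\Big),\\
 W(\la)&=\sup_{\text{disjoint systems}}\ \sum_m
   \P\big(|\langle fu_m,v_m\rangle|>\la\big),\\
 d_f(\la)&=\kappa(\la)+W(\la).
\end{align*}
Thus $\kappa$ is the expected number of long lines, where any line may be removed
in advance at the price $1$. The function $W$ counts large values of the bilinear
form in fixed disjoint directions. Each probability above is the tail of a scalar
sum of independent variables. Here is the main theorem.

\begin{theorem}\label{main}
Let $f$ be an $n\times n$ matrix with independent symmetric real entries. For every
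symmetric norm $X$ on $\R^n$ and $1\le p<\infty$,
\[
 \frac1{c_0}\Delta_{p,X}(d_f)\le\big(\E\|f\|_{S_X}^p\big)^{\frac1p}
 \le\frac{c_0\,p}{1+\ln p}\,\Delta_{p,X}(d_f).
\]
The factor $p/(1+\ln p)$ cannot be replaced by one of smaller order.
\end{theorem}

Entries which are not symmetric, complex entries and selfadjoint matrices reduce
to this case (Remark \ref{general}). The theorem follows from an estimate for the
counting function $N_a(\la)=|\{k\mid s_k(a)>\la\}|$.

\begin{theorem}\label{count}
There is an absolute constant $C$ such that, for $f$ as above and all $\la>0$,
\[
 \E N_f(C\la)\le C\,d_f(\la)\qquad\text{and}\qquad
 \P\Big(N_f\big(\tfrac\la C\big)\ge\frac{d_f(\la)}C\Big)\ge\frac{\min\{1,d_f(\la)\}}C .
\]
\end{theorem}

In particular, $\min\{1,d_f\}$ describes the whole tail of the operator norm
$\|f\|$. At the heart of the upper bound is an inequality for random signs. Let
$\circ$ be the entrywise product, $\eps=(\eps_{ij})$ a matrix of independent
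uniform signs, $|a|=(|a_{ij}|)$, and
\[
 \si(a)=\max_{x\in V}\ell_x(a),\qquad
 R_q(a)=\max\Big\{\big\||a|\circ z\big\|\ \Big|\ 0\le z_{ij}\le1,\
 \sum_{i,j}z_{ij}^2\le q\Big\}.
\]

\begin{theorem}\label{comb}
If $a=a_U$ and $q\ge1$ is an integer, then
\[
 \E\sum_ks_k(\eps\circ a)^{2q}\le|U|\,\big(14\,(\si(a)+R_q(a))\big)^{2q}.
\]
\end{theorem}

The left side is a weighted count of the closed walks of length $2q$ which use
every edge an even number of times. As an application we obtain the following,
where $\Log k=\max\{1,\ln k\}$.

\begin{theorem}\label{op}
For every matrix $f$ with independent symmetric real entries,
\begin{equation}\label{op1}
 \E\|f\|\ \sim\ \E\si(f)+\sup_{\text{\rm disjoint systems}}
 \E\max_m|\langle fu_m,v_m\rangle| .
\end{equation}
Moreover, the conjecture of Lata\l a and \'Swi\k{a}tkowski holds: for every real
matrix $a$,
\begin{equation}\label{op2}
 \E\|\eps\circ a\|\ \sim\ \si(a)+\max_{1\le k\le n}\ \min_{|I|\le k}\
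 \sup_{\|u\|_2,\|v\|_2\le1}\Big\|\sum_{i,j\notin I}a_{ij}\eps_{ij}v_iu_j
 \Big\|_{L_{\Log k}},
\end{equation}
where $I$ ranges over subsets of $\{1,\dots,n\}$.
\end{theorem}

Here $\sim$ means equivalence up to absolute constants, and $c_0$ denotes an
absolute constant which may change from line to line. We regard the positions of
a matrix as the edges $e=\{x,y\}$ of the complete bipartite graph on $V$, and
write $a_e=a_{xy}=a_{yx}$. If $x,y$ are two rows or two columns, then $a_{xy}=0$.
We use the standard inequalities
\begin{equation}\label{weyl}
 N_{a+b}(\la+\mu)\le N_a(\la)+N_b(\mu),\qquad
 N_a(\la)\le|I|+N_{a_{V\setminus I}}(\la),
\end{equation}
and, for integers $m\ge1$,
\begin{equation}\label{dil}
 \Big\|\sum_{k=1}^n\alpha_{\lceil k/m\rceil}e_k\Big\|_X
 \le m\Big\|\sum_{k=1}^n\alpha_ke_k\Big\|_X .
\end{equation}
Section 1 contains the lower estimates. In section 2 we reduce the upper bounds to
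Theorem \ref{comb} and a second combinatorial estimate. Both are proved in section
3. The applications, including Theorem \ref{op}, are in section 4.

\section{The lower estimate}

If $\xi$ is a sum of independent indicator variables with mean $m$, then
$\E\xi^2\le m^2+m$, and the Paley--Zygmund inequality gives
\begin{equation}\label{pz}
 \P(\xi\ge m/2)\ge\tfrac18\min\{1,m\}.
\end{equation}
If $Z$ is a sum of independent variables with values in $[0,1]$, its variance is
at most $\E Z$. By Chebyshev's inequality,
\begin{equation}\label{cheb}
 \E Z\ge4\quad\Longrightarrow\quad\P(Z>1)\ge\tfrac59 .
\end{equation}

\begin{lemma}\label{mask}
Let $f$ have independent symmetric entries, and let $\delta$ be a matrix of zeros
and ones which is independent of $f$. Then
$\P(N_{\delta\circ f}(\la)\ge t)\le2\,\P(N_f(\la)\ge t/2)$.
\end{lemma}

\pf{Proof} The matrix $f'=2\delta\circ f-f$ has the same distribution as $f$, and
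$N_{\delta\circ f}(\la)\le N_f(\la)+N_{f'}(\la)$ by \eqref{weyl}.\qed

\begin{lemma}\label{rows}
Let $g$ have independent symmetric entries with
$\sum_x\E\min\{1,g_{xy}^2\}\le4$ for every column $y$. Let $m$ be the expected
number of rows of length greater than $1$. Then
\[
 \P\big(N_g(\tfrac12)\ge m/1280\big)\ge\tfrac1{16}\min\{1,m\}.
\]
\end{lemma}

\pf{Proof} Let $\xi$ be the number of these rows. Since $\xi\ge1$ implies
$\|g\|>1$, the case $m\le1$ follows from \eqref{pz}. Assume $m>1$. Normalize the
$\xi$ long rows and replace the others by zero. The resulting matrix $w$ has
independent rows, and its distribution is invariant under changes of signs.
Moreover $w_{xy}^2\le\min\{1,g_{xy}^2\}$ and $N_w\le N_g$. The matrix $G=ww^*$ has
trace $\xi$ and rank at most $\xi$, and
\[
 \E\tr G^2=m+\sum_{x\ne x'}\sum_y\E w_{xy}^2\,\E w_{x'y}^2\le5m .
\]
If $\nu$ eigenvalues of $G$ exceed $\frac12$, then
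$\xi\le\frac\xi2+(\nu\tr G^2)^{1/2}$. With probability at least
$\frac18-\frac1{16}$ we have both $\xi\ge m/2$ and $\tr G^2\le80m$. In that case
$N_g(\frac12)\ge\nu\ge m/1280$.\qed

\pf{Proof of the lower estimate in Theorem \ref{count}} By homogeneity let
$\la=1$. Suppose first that $W(1)\ge\kappa(1)$. Choose a disjoint system for which
the number $\xi$ of indices $m$ with $|\langle fu_m,v_m\rangle|>1$ has mean at
least $d_f(1)/4$. Let $\delta$ be the indicator of the union of the rectangles
$\operatorname{supp}v_m\times\operatorname{supp}u_m$. Then $\delta\circ f$ is a
direct sum of independent blocks, and $N_{\delta\circ f}(1)\ge\xi$. Now apply
\eqref{pz} and Lemma \ref{mask}.

Suppose next that $\kappa(1)\ge W(1)$, and put $Z_e=\min\{1,f_e^2\}$. Choose
$\theta_e\in[0,1]$ so that $\sum_e\theta_e$ is maximal subject to
\[
 \sum_{e\ni x}\theta_e\,\E Z_e\le4\qquad(x\in V).
\]
Let $I$ be the set of lines for which equality holds. By maximality, $\theta_e=1$
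whenever $e$ has no endpoint in $I$. Let $g=\delta\circ f$, where the $\delta_e$
are independent indicators with means $\theta_e$, independent of $f$. For $x\in I$
we have $\P(\ell_x(g)>1)\ge\frac12$ by \eqref{cheb}. For $x\notin I$ we have
$\ell_x(g)\ge\ell_x(f_{V\setminus I})$. Hence
\[
 \kappa(1)\le2\sum_{x\in V}\P(\ell_x(g)>1).
\]
Therefore Lemma \ref{rows} applies to $g$ or to its transpose with
$m\ge\kappa(1)/4\ge d_f(1)/8$. We conclude with Lemma \ref{mask}.\qed

\pf{Proof of the lower estimate in Theorem \ref{main}} We may take $C$ to be an
integer. By \eqref{hstar},
\begin{equation}\label{layer}
 \int_0^1h^*(t)^pdt=\int_0^\infty p\la^{p-1}\min\{1,d_f(\la)\}\,d\la .
\end{equation}
We have just shown that $\P(\|f\|>\la/C)\ge\min\{1,d_f(\la)\}/C$. So
\eqref{layer} is at most $C^{p+1}\E\|f\|^p\le C^{p+1}\E\|f\|_{S_X}^p$. If
$0<\la<h^*(k)$, then $d_f(\la)>k$, and hence
$\P(s_{\lceil k/C\rceil}(f)>\la/C)\ge1/C$. This gives
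$h^*(k)\le C^2\,\E s_{\lceil k/C\rceil}(f)$. By \eqref{dil} and convexity,
\[
 \Big\|\sum_kh^*(k)e_k\Big\|_X\le C^3\Big\|\sum_k\E s_k(f)\,e_k\Big\|_X
 \le C^3\,\E\|f\|_{S_X}.
\]
\qed

\section{The upper bound}

We shall condition on the moduli of the entries and apply Theorem \ref{comb} to
suitable blocks. To control $R_q$ on these blocks we delete lines. The number of
lines to be deleted is
\[
 \tau_q(a)=\min\big\{|D|\ \big|\ D\subset V,\ R_q(a_{V\setminus D})\le19\big\}.
\]
The directions which make $R_q$ large depend on the random moduli, whereas those
in $W$ are fixed. The next proposition bridges this gap. It is proved in section 3.

\begin{prop}\label{trees}
There is an absolute constant $A_0\ge2$ with the following property. Let $f$ have
independent symmetric entries with $\sum_{e\ni x}\E\min\{1,f_e^2\}\le4$ for all
$x\in V$. Let $b$ be any random matrix with $0\le b_e\le|f_e|$ and $\si(b)\le1$.
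Then
\[
 \E\,\tau_q(b)\le A_0^q\,W(1)\qquad(q=1,2,\dots).
\]
\end{prop}

The following lemma removes the dimension from Theorem \ref{comb}. The use of
layers of doubly exponential size is taken from \cite{LHY}.

\begin{lemma}\label{layers}
Let $A\ge4$ and $k>0$. Let $a$ be a fixed matrix with $\si(a)\le1$ and
$\tau_q(a)\le kA^q$ for all $q\ge1$. Then $\E N_{\eps\circ a}(C_A)\le C_A\,k$, where
$C_A$ depends only on $A$.
\end{lemma}

\pf{Proof} Put $B=2A$, $q_j=3^j$ and $\delta_j=(2B)^{-q_j}$ for $j\ge0$. Let $D_j$
attain the minimum in $\tau_{q_j}(a)$. Define $U_0=D_0$ and
\[
 U_{j+1}=U_j\cup D_{j+1}\cup\Big\{y\ \Big|\ \sum_{x\in U_j}a_{xy}^2>\delta_j\Big\},
\]
except that we put $U_j=V$ as soon as $kB^{q_j}\ge2n$. The last set in the union
has at most $|U_j|/\delta_j$ elements. Since $2(2B^2)^q+A^{3q}\le B^{3q}$ for
$q\ge1$, induction gives
\begin{equation}\label{size}
 |U_j|\le kB^{q_j},\qquad|U_j|\,\delta_j\le k2^{-q_j}.
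\end{equation}
The layers $L_j=U_j\setminus U_{j-1}$, $j\ge1$, partition $V\setminus U_0$. Write
\[
 (\eps\circ a)_{V\setminus U_0}=g_1+g_2+g_3 .
\]
Here $g_1$ contains the edges inside $L_j\cup L_{j+1}$ for odd $j$, and $g_2$ the
edges between $L_j$ and $L_{j+1}$ for even $j$. The matrix $g_3$ contains the
edges between layers whose indices differ by at least $2$.

The matrices $g_1$ and $g_2$ are direct sums of blocks. Consider the block on
$L_j\cup L_{j+1}$ and put $q=q_{j-1}$. It has at most $kB^{9q}$ lines and it avoids
$D_{j-1}$, so that $\si+R_q\le20$ on this block. Let $\Lambda=400B^5$. By Theorem
\ref{comb}, the expected number of its singular values above $\Lambda$ is at most
$kB^{9q}(280/\Lambda)^{2q}\le k2^{-q}$. Summing over $j$, we get
\[
 \E N_{g_1}(\Lambda)+\E N_{g_2}(\Lambda)\le k .
\]

For $g_3$, define a $V\times V$ matrix $M$ by $M(x,y)=\eps_{xy}a_{xy}$ if
$x\in L_j$ and $y\notin U_{j+1}$ for some $j\ge1$, and $M(x,y)=0$ otherwise. Then
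$g_3$ is a submatrix of $M+M^*$, so $N_{g_3}(4)\le2N_M(2)$. The diagonal entries of
$MM^*$ are at most $1$. Let $O$ be its off-diagonal part. In each pair $x\ne x'$ we
let $x'$ be a line in the higher of the two layers, and obtain
\begin{align*}
 \E\tr O^2&=\sum_{x\ne x'}\sum_yM(x,y)^2M(x',y)^2\\
 &\le2\sum_{j\ge1}\ \sum_{x'\in L_j}\ \sum_{y\notin U_{j+1}}a_{x'y}^2
 \sum_{x\in U_j}a_{xy}^2\ \le\ 2\sum_{j\ge1}|U_j|\delta_j\ \le\ 2k .
\end{align*}
The number of eigenvalues of $MM^*$ above $4$ is at most the number of eigenvalues
of $O$ above $3$. Thus $\E N_M(2)\le2k/9$. By \eqref{weyl} and \eqref{size},
$\E N_{\eps\circ a}(2\Lambda+4)\le(B+2)k$.\qed

\pf{Proof of the upper estimate in Theorem \ref{count}} Let $\la=1$. Take a set
attaining the minimum in $\kappa(1)$, and add to it all lines whose probability in
that sum exceeds $\frac12$. We obtain a set $I$ with $|I|\le2\kappa(1)$ such that
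$g=f_{V\setminus I}$ satisfies
\[
 \sum_x\P(\ell_x(g)>1)\le\kappa(1),\qquad\max_x\P(\ell_x(g)>1)\le\tfrac12 .
\]
By \eqref{cheb}, $g$ satisfies the hypothesis of Proposition \ref{trees}. Its
function $W$ is at most that of $f$, as one sees by restricting and renormalizing
the vectors of a disjoint system. Let $J=\{x\mid\ell_x(g)>1\}$ and
$b=|g|_{V\setminus J}$. For $\eta>0$ put
\[
 k=\eta+\sum_{q\ge1}(2A_0)^{-q}\,\tau_q(b).
\]
Then $\E k\le\eta+W(1)$. The objects $J$, $b$ and $k$ depend only on $|f|$. Given
$|f|$, the matrix $g_{V\setminus J}$ is distributed as $\eps\circ b$. So Lemma
\ref{layers} with $A=2A_0$ and \eqref{weyl} give
\[
 \E N_f(C_A)\le|I|+\E|J|+C_A\,\E k\le3\kappa(1)+C_A(\eta+W(1)).
\]
Finally let $\eta\to0$.\qed

For a general symmetric norm we have to control all singular values on one event.
This is the purpose of the next lemma.

\begin{lemma}\label{var}
Let $f$ have independent rows and $\E N_f(\la)\le k$. Then
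$\P(N_f(2\la)>k+t)\le3k/t^2$ for all $t>0$.
\end{lemma}

\pf{Proof} Let $\la=1$ and $G=ff^*$. Put
$\Phi=\int_1^2N_f(\sqrt s)\,ds$, so that $N_f(2)\le\Phi\le N_f(1)$. Let $\Phi_x$ be
the same quantity after the row $x$ is deleted. This deletion replaces $G$ by a
principal submatrix. By the inertia formula for Schur complements, for all but
finitely many $s$ the number of eigenvalues above $s$ drops by one if
\[
 \big((G-s)^{-1}\big)_{xx}=\sum_j\frac{w_j}{\beta_j-s}>0,
\]
and is unchanged otherwise. Here the $\beta_j\ge0$ are the eigenvalues of $G$, and
the $w_j$ are the squared $x$-th coordinates of orthonormal eigenvectors. Let
$\alpha_x=\sum_{\beta_j>1}w_j$. For $1<s<2$, the last inequality implies
\[
 \sum_{\beta_j>1}\frac{w_j}{\beta_j-s}>\frac{1-\alpha_x}2 .
\]
Boole's identity (see \cite{Lo}) says that for $c_j\ge0$ and $\gamma>0$, the set
$\{s\in\R\mid\sum_jc_j/(\beta_j-s)>\gamma\}$ has measure $\sum_jc_j/\gamma$.
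Therefore
\[
 0\le\Phi-\Phi_x\le\min\Big\{1,\frac{2\alpha_x}{1-\alpha_x}\Big\}\le3\alpha_x .
\]
Since $\sum_x\alpha_x=N_f(1)$, the Efron--Stein inequality
\cite[Theorem 3.1]{BLM} gives
$\operatorname{Var}\Phi\le\sum_x\E(\Phi-\Phi_x)^2\le3k$. Now use Chebyshev's
inequality.\qed

We also need the inequalities of Hoffmann-J\o rgensen and Talagrand
\cite[Proposition 6.8 and Theorem 6.20]{LT}, in the following combined form. If
$S=\sum_iY_i$ is a finite sum of independent symmetric vectors in a Banach space
and $\P(\|S\|>t)\le\frac1{72}$, then for $1\le p<\infty$
\begin{equation}\label{hj}
 \big(\E\|S\|^p\big)^{\frac1p}\le\frac{c_0\,p}{1+\ln p}
 \Big(t+\big(\E\max_i\|Y_i\|^p\big)^{\frac1p}\Big).
\end{equation}

\pf{Proof of the upper estimate in Theorem \ref{main}} Fix an integer $m>C$ with
$\frac Cm+\frac{6C}{(m-C)^2}\le\frac1{72}$. If $\la>h^*(t)$, then
$\E N_f(C\la)\le Ct$. We apply Markov's inequality for $t=1/m$ and Lemma \ref{var}
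for $t=2^j$, $j\ge0$, and let $\la$ decrease to $h^*(t)$. This gives
\[
 \P\big(\|f\|>Ch^*(\tfrac1m)\big)\le\frac Cm,\qquad
 \P\big(N_f(2Ch^*(2^j))>m2^j\big)\le\frac{3C\,2^{-j}}{(m-C)^2}.
\]
Outside the union of these events,
\begin{align*}
 s_i(f)&\le Ch^*(\tfrac1m)\le Cm\int_0^1h^*(t)\,dt&&\text{for }i\le m,\\
 s_i(f)&\le2Ch^*(2^j)\le2Ch^*\big(\lceil\tfrac i{2m}\rceil\big)
 &&\text{for }m2^j<i\le m2^{j+1}.
\end{align*}
By \eqref{dil}, we conclude that
$\P(\|f\|_{S_X}>4Cm^2\Delta_{p,X}(d_f))\le\frac1{72}$. Furthermore
$\P(\|f\|>C\la)\le C\min\{1,d_f(\la)\}$, so \eqref{layer} yields
\[
 \E\max_e|f_e|^p\le\E\|f\|^p\le C^{p+1}\int_0^1h^*(t)^pdt .
\]
It remains to apply \eqref{hj} in $S_X$ to the sum of the single entries. For the
optimality see Example \ref{ex}.\qed

\section{The combinatorial estimates}

For a matrix $c$ with nonnegative entries and $v\in\R_+^V$ we put
$Q_c(v)=\sum_{e=\{x,y\}}c_ev_xv_y$. Then
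$\|c\|=2\max\{Q_c(v)\mid\|v\|_2=1\}$.

\begin{lemma}\label{orient}
Let $a$ have nonnegative entries. Let $z(x,y)\ge0$ be defined on ordered pairs,
with $\sum_xz(x,y)^2\le1$ for all $y$. Then
\[
 \sum_{x,y}a_{xy}\,z(x,y)\,v_xv_y\le\si(a)\|v\|_2^2 .
\]
In particular, the restriction of $a$ to the edges of a forest has norm at most
$2\si(a)$.
\end{lemma}

\pf{Proof} By the Cauchy--Schwarz inequality, the sum is at most
\[
 \Big(\sum_{x,y}a_{xy}^2v_x^2\Big)^{\frac12}
 \Big(\sum_{x,y}z(x,y)^2v_y^2\Big)^{\frac12}.
\]
For a forest, choose roots and let $z(x,y)=1$ if $x$ is the parent of $y$, and
$z(x,y)=0$ otherwise.\qed

To prove Theorem \ref{comb} we let the random matrix act on Walsh polynomials of
degree at most $q$. Such compressions are known as Kikuchi matrices, see
\cite{WEM}. A basis vector is a line $y$ together with a set $E$ of edges. The main
point is to condition on a random half $F$ of $E$. The degree of $y$ in $F$ then
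controls its degree in $E$, and the degrees in $F$ add up to at most $2q$.

\pf{Proof of Theorem \ref{comb}} We may assume that $a_e\ge0$. Let $g$ be the
selfadjoint $V\times V$ matrix $(\eps_{xy}a_{xy})$. It acts by multiplication on
the space of $\ell_2(V)$-valued square integrable functions of $\eps$. Write
$\psi(y,E)$ for the coefficient of $e_y\prod_{e\in E}\eps_e$ in such a function.
Then
\[
 (g\psi)(y,E)=\sum_{e=\{x,y\}}a_e\,\psi(x,E\triangle\{e\}).
\]
Let $\Pi$ be the orthogonal projection onto the coordinates with $|E|\le q$. For
the constant function $e_x$ we have $g^qe_x=(\Pi g\Pi)^qe_x$. Hence
\[
 \E\sum_ks_k(\eps\circ a)^{2q}\le\sum_{x\in U}\E\|g^qe_x\|_2^2
 \le|U|\,\|\Pi g\Pi\|^{2q}.
\]
The operator $\Pi g\Pi$ has a symmetric matrix with nonnegative entries. So it
suffices to show that $\langle g\psi,\psi\rangle\le14(\si(a)+R_q(a))$ for every
unit vector $\psi=\Pi\psi$ with nonnegative coefficients. By symmetry,
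\begin{equation}\label{energy}
 \langle g\psi,\psi\rangle=2\sum_{x,y}a_{xy}\sum_{E\ni e}
 \psi(x,E\setminus e)\,\psi(y,E),
\end{equation}
where $(x,y)$ runs through the ordered pairs which form an edge $e=\{x,y\}$.

Let $\deg_E(y)$ be the number of edges of $E$ at $y$. For $F\subset E$, put
$\chi(y,E,F)=1$ if $\deg_E(y)\le2\deg_F(y)+1$, and $\chi(y,E,F)=0$ otherwise. Let
$y\in e\in E$, and let $F$ be a uniformly distributed subset of $E\setminus e$.
Then $\deg_F(y)$ is binomial with parameters $\deg_E(y)-1$ and $\frac12$. Therefore
\begin{equation}\label{half}
 1\le2\sum_{F\subset E\setminus e}2^{-(|E|-1)}\chi(y,E,F).
\end{equation}
For every set $F$ of at most $q$ edges, define nonnegative numbers by
\[
 \alpha_F(x)^2=\sum_{E\supset F}2^{-|E|}\psi(x,E)^2,\qquad
 \beta_F(x,y)^2=\sum_{E\supset F\cup\{e\}}2^{-|E|}\chi(y,E,F)\,\psi(y,E)^2 .
\]
Then $\sum_F\|\alpha_F\|_2^2=1$. Moreover $\beta_F(x,y)=z_F(x,y)\alpha_F(y)$ with
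\[
 0\le z_F(x,y)\le1,\qquad\sum_xz_F(x,y)^2\le2\deg_F(y)+1 ,
\]
because each $E$ occurs in $\sum_x\beta_F(x,y)^2$ exactly $\deg_E(y)$ times. We
insert \eqref{half} into \eqref{energy}. For fixed $F,x,y$ we apply the
Cauchy--Schwarz inequality to the sum over $E$. The result is
\[
 \langle g\psi,\psi\rangle\le4\sqrt2\,\sum_F\sum_{x,y}a_{xy}\,z_F(x,y)\,
 \alpha_F(x)\alpha_F(y).
\]

Fix $F$. By Lemma \ref{orient}, the terms with $\deg_F(y)=0$ contribute at most
$\si(a)\|\alpha_F\|_2^2$. For the other terms,
\[
 \sum_{\deg_F(y)\ge1}\ \sum_xz_F(x,y)^2\le3\sum_y\deg_F(y)\le6q .
\]
Let $z_e$ be the largest of the at most two numbers $z_F(x,y)$ in this sum which
belong to the edge $e$, and $z_e=0$ if there is none. Then $z/\sqrt6$ is admissible
in the definition of $R_q$. So these terms contribute at most
$2Q_{a\circ z}(\alpha_F)\le\sqrt6\,R_q(a)\|\alpha_F\|_2^2$. We sum over $F$ and note
that $4\sqrt{12}<14$.\qed

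We turn to Proposition \ref{trees}. Its proof is a union bound over connected sets,
a device used for random signs in \cite{BL,L2}. In our setting there are too many
connected sets, and we count them through weighted spanning trees.

Let $\mathcal T_q$ be the set of trees $T$ in the complete bipartite graph on $V$
which have at least one edge and whose vertices carry integer labels $r_x\ge1$ with
$\sum_xr_x\le4q$. The vertex set $V(T)$ has at most $4q$ elements. For a matrix $c$
with nonnegative entries we put
\[
 \omega_T(c)=\prod_{e=\{x,y\}\in T}r_xr_y\,c_e .
\]
We write $b^{[T]}$ for the matrix $b_{V(T)}$ with the entries on the edges of $T$
replaced by zero. We call $T$ \emph{bad for} $b$ if $R_q(b^{[T]})>10$.

\begin{lemma}\label{witness}
Let $b$ have nonnegative entries and $\si(b)\le1$. Then
\[
 \tau_q(b)\le4q\sum_{T\in\mathcal T_q\ \text{\rm bad for }b}\omega_T(b\circ b).
\]
\end{lemma}

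\pf{Proof} We claim that if $R_q(b)>19$, then there is a set $U$ of at most $2q$
nonzero lines such that the bad trees with $V(T)\subset U$ have total weight at
least $\frac12$. Given this claim, we delete $U$ and repeat until $R_q\le19$.
Different steps use different trees, and the lemma follows.

Choose an admissible $z$ with $\|b\circ z\|>19$ which vanishes where $b$ does. Put
$m_x=\sum_{e\ni x}z_e^2$ and $U=\{x\mid m_x\ge1\}$. For $x\in U$ let
$r_x=\lceil m_x\rceil$. Since $\sum_xm_x\le2q$, we have $|U|\le2q$ and
$\sum_{x\in U}r_x\le4q$.

We discard two kinds of edges. The first are those with an endpoint outside $U$. We
direct each of them towards such an endpoint. By Lemma \ref{orient}, they form a
part of $b\circ z$ of norm at most $2$. The second are the edges inside $U$ with
$b_e<z_e/\sqrt{r_xr_y}$. They form a part of norm at most $1$, because on these
edges
\[
 \sum b_ez_ev_xv_y\le\frac12\sum z_e^2\Big(\frac{v_x^2}{r_x}+\frac{v_y^2}{r_y}\Big)
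 \le\frac12\|v\|_2^2 .
\]
We put $z_e=0$ on all discarded edges, keeping $U$ and the labels. Now $z=z_U$,
\begin{equation}\label{prune}
 z_e^2\le r_xr_yb_e^2\quad\text{for }e=\{x,y\}\subset U,
\end{equation}
and there is a unit vector $v\ge0$ with $Q_{b\circ z}(v)>8$.

Let $H$ be the random graph on $U$ which contains each edge $e$ independently with
probability $z_e^2$. We show that the edges between different components of $H$
matter little. This is a variant of the sampling lemma in \cite{KKT}. Let $\rho_e$
be the probability that the endpoints of $e$ are not connected in $H\setminus e$.
Then $e$ is a bridge of $H$ with probability $z_e^2\rho_e$. The bridges form a
forest, and on the edges of a forest $\sum\min\{v_x,v_y\}^2\le\|v\|_2^2=1$. Hence
the expected contribution to $Q_{b\circ z}(v)$ of the edges between different
components is at most
\[
 \sum_eb_ez_e\rho_ev_xv_y\le\Big(\sum_eb_e^2\max\{v_x,v_y\}^2\Big)^{\frac12}
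 \Big(\sum_ez_e^2\rho_e\min\{v_x,v_y\}^2\Big)^{\frac12}\le1 .
\]
With probability at least $\frac12$ this contribution is at most $2$. In that case
the edges inside the components contribute more than $6$, and so
$\|(b\circ z)_{U'}\|>12$ for some component $U'$. Let $T\subset H$ be a spanning
tree of $U'$, with the labels $r_x$. By Lemma \ref{orient} we have
$\|b^{[T]}\circ z\|>10$, so $T$ is bad. We sum over all bad trees in $U$ with these
labels and use \eqref{prune}:
\[
 \frac12\le\sum_T\P(T\subset H)=\sum_T\prod_{e\in T}z_e^2\le\sum_T\omega_T(b\circ b).
\]
\qed

\begin{lemma}\label{number}
Let $c_e\ge0$ and $\sum_{e\ni x}c_e\le4$ for all $x$. Then, for every $x\in V$,
\[
 \sum_{T\in\mathcal T_q,\ x\in V(T)}\omega_T(c)\le(16e)^{4q}.
\]
\end{lemma}

\pf{Proof} Let $\theta=1/(16e)$. Consider all labelled trees with root $x$, root
label $r$ and height at most $l$. Here we allow a single vertex and put no bound on
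the labels. Let $w_l(x,r)$ be the sum of $\omega_T(c)\,\theta^{\sum_yr_y}$ over these
trees. We show by induction that $w_l(x,r)\le16^{-r}$. This is clear for $l=0$. A
tree is determined by the children of its root and their subtrees. Since
$\sum_{r'\ge1}r'16^{-r'}\le\frac14$, we get
\[
 w_{l+1}(x,r)\le\theta^r\prod_y\Big(1+rc_{xy}\sum_{r'}r'w_l(y,r')\Big)
 \le\theta^re^r=16^{-r}.
\]
Thus $\sum_rw_l(x,r)\le1$ for all $l$. For $T\in\mathcal T_q$ we have
$\theta^{\sum_yr_y}\ge\theta^{4q}$, which gives the assertion.\qed

The last lemma combines a net argument with a simple form of Montgomery-Smith's
lower estimate for Rademacher sums \cite{M1}. For $U\subset V$ let $\pi(U)$ be the
supremum of $\P(|\langle fu,v\rangle|>1)$, where the unit vectors $u$ and $v$ are
supported on the columns and on the rows in $U$, respectively.

\begin{lemma}\label{net}
Let $f$ have independent symmetric entries, and let $U$ contain a row and a column.
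Then $\P(R_q(f_U)>10)\le6e^q\,9^{|U|}\,\pi(U)$.
\end{lemma}

\pf{Proof} Take $\frac14$-nets of the two unit spheres, with at most $9^{|U|}$ pairs
$(u,v)$ in all. The norm of a matrix supported on $U$ is at most twice the maximum
of its bilinear form on these pairs. So if $R_q(f_U)>10$, then for one of the pairs
the numbers $c_{ij}=|f_{ij}v_iu_j|$ satisfy
\begin{equation}\label{event}
 \sum_ec_ez_e>5\quad\text{for some $z$ with }0\le z_e\le1,\ \sum_ez_e^2\le q .
\end{equation}
Given $|f|$, the variable $\langle fu,v\rangle$ is distributed as
$S=\sum_ec_e\eps_e$. It suffices to show that \eqref{event} implies
$\P_\eps(|S|>1)\ge e^{-q}/6$, for then \eqref{event} has probability at most
$6e^q\pi(U)$.

If $\sum c_e^2\ge4$, then $\E S^4\le3(\E S^2)^2$ and the Paley--Zygmund inequality
give $\P_\eps(|S|>1)\ge\frac3{16}$. Otherwise, let $\nu$ be the probability measure
with density $\prod_e(1+z_e\eps_e)$. Under $\nu$, the sum $S$ has mean greater than
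$5$ and variance less than $4$. By the inequalities of Chebyshev and
Cauchy--Schwarz,
\[
 \tfrac9{16}\le\nu(S>1)^2\le\P_\eps(S>1)\prod_e(1+z_e^2)\le e^q\,\P_\eps(S>1).
\]
\qed

\pf{Proof of Proposition \ref{trees}} Let $Z_e=\min\{1,f_e^2\}$ and $c_e=\E Z_e$.
Then $\omega_T(b\circ b)\le\omega_T(Z)$. Since $R_q$ is monotone in the moduli of
the entries, a tree which is bad for $b$ is bad for $f$. The event that $T$ is bad
for $f$ is independent of the entries on $T$, and it implies $R_q(f_{V(T)})>10$.
Lemmas \ref{witness} and \ref{net} therefore give
\[
 \E\,\tau_q(b)\le24q\,e^q\,9^{4q}\sum_{T\in\mathcal T_q}\omega_T(c)\,\pi(V(T)).
\]
Choose $U_1,U_2,\dots$ among the sets $V(T)$ as follows. The set $U_m$ maximizes
$\pi$ among those disjoint from $U_1,\dots,U_{m-1}$, and we stop when there is none
left. Then $\sum_m\pi(U_m)\le W(1)$. Every $V(T)$ meets some $U_m$, and for the
first such $m$ we have $\pi(V(T))\le\pi(U_m)$. By Lemma \ref{number},
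\[
 \sum_T\omega_T(c)\,\pi(V(T))\le\sum_m\pi(U_m)\sum_{x\in U_m}\
 \sum_{V(T)\ni x}\omega_T(c)\le4q\,(16e)^{4q}\,W(1).
\]
The product of all the factors is at most $A_0^q$ for an absolute constant
$A_0$.\qed

\begin{exam}\label{ex}\rm
(a) Let $f$ be diagonal with entries $f_i$, and let $d$ be as in Theorem
\ref{junge}. Then $W=d$ and $\kappa\le2d$, so Theorem \ref{main} contains Theorem
\ref{junge}. Now let $|f_i|$ be an indicator with mean $1/n$, and let $X=\ell_1^n$.
Then $h^*\le1_{(0,3)}$ and $\Delta_{p,X}(d_f)\le3$. On the other hand,
$\P(\|f\|_{S_1}=k)\ge e^{-1}k^{-k}$ for $1\le k\le n$. The choice
$k=\lceil p/(1+\ln p)\rceil$ shows that the order in Theorem \ref{main} is optimal.

(b) The term $\kappa$ cannot be omitted. If $f$ consists of one row of random signs,
then $\|f\|=\sqrt n$, while $W(\la)\le2e^{-\la^2/2}$.

(c) The term $W$ cannot be omitted. As in \cite{S}, let $f$ be the direct sum of
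$2^{m^2}$ independent $m\times m$ matrices of random signs. Then $\kappa(\la)=0$ for
$\la\ge\sqrt m$, while $W(\la)\ge1$ for $\la<m$.
\end{exam}

\section{Application to noncommutative $L_p$-spaces and the operator norm}

In this section $f$ has independent symmetric real entries, unless we say
otherwise. We regard it as affiliated with the von Neumann algebra
$\mathcal M=L_\infty(\Omega)\otimes M_n$, with the trace $\E\otimes\tr$.

\begin{cor}\label{lp}
With constants independent of $1\le p<\infty$,
\[
 \|f\|_{L_p(\mathcal M)}=\big(\E\|f\|_{S_p}^p\big)^{\frac1p}\sim
 \Big(\int_0^\infty p\la^{p-1}\big(\kappa(\la)+W(\la)\big)\,d\la\Big)^{\frac1p}.
\]
\end{cor}

\pf{Proof} Since $N_f$ takes integer values, Theorem \ref{count} implies
\[
 C^{-1}\,\E N_f(C\la)\le d_f(\la)\le C^2\,\E N_f(\la/C).
\]
Now integrate against $p\la^{p-1}d\la$.\qed

The first part of the next corollary says that the moments of $\|f\|_{S_X}$ are
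governed by the generalized singular numbers of $f$ in $\mathcal M$. The second
part extends the principle of \cite{LHY}, that rows and columns suffice for
Gaussian entries, to all unitarily invariant norms.

\begin{cor}\label{other}
The two inequalities of Theorem \ref{main} remain true
\begin{enumerate}
\item[(i)] with $d_f(\la)$ replaced by $\E N_f(\la)$;
\item[(ii)] with $d_f$ replaced by $\kappa$, provided that $f_e=y_e\gamma_e$, where
the $\gamma_e$ are standard Gaussian and all variables $y_e,\gamma_e$ are
independent.
\end{enumerate}
\end{cor}

\pf{Proof} The proof of Theorem \ref{main} used only that $d_f$ is non-increasing
and satisfies the two inequalities of Theorem \ref{count}. The function $\E N_f$
satisfies them with $C^2$ in place of $C$. This proves (i).

For (ii), the second inequality holds because $\kappa\le d_f$. To prove the first,
let $I$ attain the minimum in $\kappa(\la)$, and condition on $y=(y_e)$. In a
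disjoint system, the supports of at most $|I|$ pairs meet $I$. For any other pair,
$\langle fu_m,v_m\rangle$ is Gaussian with variance at most $y_e^2$, for some
position $e$ in its rectangle. Its tail is therefore at most that of
$\ell_x(f_{V\setminus I})$, where $x$ is the row of $e$. Different pairs give
different rows. So the conditional versions of both $W(\la)$ and $\kappa(\la)$ are
at most $|I|+\sum_{x\notin I}\P(\ell_x(f_{V\setminus I})>\la\mid y)$. We apply
Theorem \ref{count} conditionally and take expectations. This gives
$\E N_f(C\la)\le2C\kappa(\la)$.\qed

\pf{Proof of Theorem \ref{op}} The lower estimate in \eqref{op1} is obvious. The
lower estimate in \eqref{op2} is the theorem of Lata\l a and \'Swi\k{a}tkowski
\cite{LS}. Let $\gamma$ be the right side of \eqref{op1}, or of \eqref{op2} with
$f=\eps\circ a$. We may assume that $0<\gamma<\infty$. We claim that
$d_f(t\gamma)\le\varphi(t)$ for $t\ge2$, where $\varphi$ is a universal function
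which tends to $0$ at infinity. Given this claim, Theorem \ref{count} yields
$\P(\|f\|>c_0\gamma)\le\frac1{72}$. Since $\E\max_e|f_e|\le\gamma$, inequality
\eqref{hj} then gives $\E\|f\|\le c_0\gamma$.

If the union of independent events has probability at most $1/t\le\frac12$, then
their probabilities add up to at most $-\ln(1-1/t)\le2/t$. We apply this and
Markov's inequality to the rows and to the columns, and get
$\kappa(t\gamma)\le4/t$. In case \eqref{op1}, the same argument gives
$W(t\gamma)\le2/t$.

In case \eqref{op2}, fix a disjoint system and order it so that the numbers
$p_m=\P(|\langle fu_m,v_m\rangle|>t\gamma)$ are non-increasing. Since
$\E|\langle fu_m,v_m\rangle|\le\max_e|a_e|\le\gamma$, we have $p_m\le1/t$. Let $I$
attain the minimum for $k$ in \eqref{op2}. Among the first $2k+1$ pairs there is one
for which both supports avoid $I$. By Markov's inequality,
$p_{2k+1}\le t^{-\Log k}$. Hence
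\[
 W(t\gamma)\le\frac2t+2\sum_{k\ge1}t^{-\Log k},
\]
and this tends to $0$ as $t\to\infty$.\qed

\begin{rem}\label{general}\rm
Write $\|f\|_{p,X}=(\E\|f\|_{S_X}^p)^{1/p}$. If $f$ has arbitrary independent
integrable entries and $f'$ is an independent copy, then
\[
 \|f\|_{p,X}\sim\|\E f\|_{S_X}+\|f-f'\|_{p,X},
\]
and Theorem \ref{main} applies to $f-f'$. Complex entries are treated through their
real and imaginary parts, and rectangular matrices by adding zeros.

Finally, let $f=f^*$ be real, with independent symmetric entries on and above the
diagonal. Let $f^0$ be its diagonal and $f^+$ its strictly upper triangular part.
Then $\|f\|_{p,X}\sim\|f^0\|_{p,X}+\|f^+\|_{p,X}$. Only the estimate of $f^+$ by $f$
needs an argument. Let $P$ be a uniformly distributed coordinate projection. The
average of $Pf^+(1-P)$ over $P$ is $f^+/4$. For fixed $P$, this matrix is a
conditional expectation of $Pf(1-P)$, whose entries are independent. Hence
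$\|f^+\|_{p,X}\le4\|f\|_{p,X}$.
\end{rem}

\end{document}
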